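# Lossless Transmission of Correlated Sources over Multiple Access Channels: A Computability Dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two encoders observe correlated memoryless sources and share a discrete memoryless multiple access channel, and the decoder must reproduce both sources. A computable necessary and sufficient condition for reliable transmission has been sought since the 1980 work of Cover, El Gamal, and Salehi. This work determines the sources for which such a condition exists. If the sources are conditionally independent given their common part, a known single-letter formula applies. For every other fixed pair of sources with computable probabilities, it is undecidable whether the pair can be sent over a given channel, and the maximal number of source symbols per channel use cannot be approximated to within any additive constant. The result covers any two dependent bits that do not determine each other. The proof builds a channel whose reliable codes must encode a finite action of a free group.

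**Index Terms.** Lossless source coding, Slepian-Wolf, multiple access channel, joint source-channel coding, single-letter characterization, maximal correlation, undecidability.

## I. Introduction

We consider the lossless reproduction of two correlated, separately encoded sources in two scenarios:

1. *Separate links:* Each encoder has its own noiseless link to the decoder.
2. *Shared channel:* The encoders supply the two inputs of a discrete memoryless multiple access channel (MAC), and the decoder sees its output.

The first scenario is understood in detail. Slepian and Wolf [1] find its rate region, Tan and Kosut [2] find the second-order term, and Chen, Effros, and Kostina [3] find the third-order term.

In the second scenario, even the first-order limit is unknown in general. Slepian and Wolf [4] solve the case in which all dependence between the sources lies in a part that both encoders observe. For arbitrary sources, Cover, El Gamal, and Salehi [5] give a single-letter sufficient condition and a limiting multi-letter characterization. Dueck [6] shows by example that their single-letter condition is not necessary. Later work improves the sufficient conditions [7] and derives necessary ones [8], [9], but the two sides do not meet [10, Ch. 14].

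We show that the case solved in [4] is the only one that can be solved. Fix any pair of sources with computable probabilities that are dependent given their common part. Theorem 3 converts a Turing machine into a MAC that carries this pair if and only if the machine halts, with a computable gap in both rate and error probability. Three consequences follow for each such pair (Corollary 4).

- No single-letter or finite-letter formula that can be evaluated describes the limit.
- No computable sequence of converse bounds converges to the limit.
- For rational sources, the blocklength needed for reliable transmission has no computable bound. This contrasts with the explicit expansions available for separate links [3].

The channel we build can carry the sources only if certain faint output bits are almost uniform. This forces prescribed functions of the inputs to have zero mean and to be uncorrelated across time. The mean constraints confine some inputs to a space whose dimension is linear in the blocklength, and we require twice as many such inputs as the space has dimensions. Each is multiplied by a gate. The products can be uncorrelated only if the channel uses are paired so that their gates match. These pairings define a group action, on which the channel runs an undecidable test.

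Several ingredients come from earlier work. The undecidable test is due to Bowen, Chapman, Lubotzky, and Vidick [11], [12], who build on MIP\* = RE [13]. The tensorization of maximal correlation is due to Witsenhausen [14], and Kang and Ulukus [8] use the spectrum of the source to derive converses for the present problem. Leditzky et al. [15] build MACs that score a two-player game. Expanding information around a nearly useless channel is standard [16]. A channel component that works only when its inputs agree appears in [6].

Section II sets notation. Section III defines the problem, reviews what is known, and states the main result. Section IV introduces moment systems and proves that they are undecidable. Section V realizes a moment system as a channel and proves the main result. Section VI concludes, and the appendices prove two auxiliary lemmas.

## II. Notation

Let $[n]\triangleq\{1,\ldots,n\}$. Logarithms are natural, and $H_b$ is the binary entropy function. For real random variables, $\langle f,g\rangle\triangleq\mathbb E[fg]$ and $\|f\|^2\triangleq\langle f,f\rangle$. The operator, Frobenius, and trace norms are $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$, and $\|\cdot\|_1$.

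The source pair $(U,V)$ has a finite alphabet and is stationary and memoryless. Its *common part* $W$ [17] is the connected component containing $(U,V)$ in the bipartite graph formed by the support of $P_{UV}$. Thus $W$ is a function of $U$ and also of $V$.

For each $w$, consider the operator $f\mapsto\mathbb E[f(U)\,|\,V,W=w]$ on functions with zero mean given $W=w$. Its singular values are less than 1 [14]. Suppose that $I(U;V|W)>0$, and let $\rho\in(0,1)$ be the largest singular value over all $w$. Let $d_w\ge0$ be its multiplicity for $w$, and let $\bar d\triangleq\mathbb E[d_W]>0$. Choose corresponding orthonormal singular functions $\phi_{w,k}(u)$ and $\psi_{w,k}(v)$, $k\in[d_w]$. Given $W=w$, these have mean 0 and variance 1, and $\mathbb E[\phi_{w,k}(U)\psi_{w,k}(V)]=\rho$.

Now condition on $W^N=w^N$. The random variables $\phi_{w_j,k}(U_j)$ form an orthonormal basis of a space $\mathcal H$ of dimension
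$$d(w^N)\triangleq\sum_{j=1}^N d_{w_j}.$$
The singular values of a tensor product are products of singular values. Hence there is a $\rho_2<\rho$, depending only on $P_{UV}$, such that every function $a$ of $U^N$ satisfies
$$\big\|\mathbb E[a|V^N]\big\|^2\le(\mathbb E a)^2+\rho^2\,\mathrm{Var}[a]-(\rho^2-\rho_2^2)\|a^\perp\|^2,\tag{1}$$
where $a^\perp$ is the component of $a$ orthogonal to $\mathcal H$ and to the constants.

The source is fixed throughout. Our algorithms may therefore depend on its support and on the multiplicities $d_w$. If $P_{UV}$ has computable entries, then $\rho$ is computable and the singular functions can be chosen computable.

## III. Multiple Access Source-Channel Coding

### A. Definitions

A MAC is a transition matrix $P_{Y|X_1X_2}$ on finite alphabets, used memorylessly. A MAC given as input to an algorithm has rational entries.

**Definition 1 (Code).** An $(N,n,\epsilon)$ code consists of encoders $\mathcal U^N\to\mathcal X_1^n$ and $\mathcal V^N\to\mathcal X_2^n$ and a decoder $\mathcal Y^n\to\mathcal U^N\times\mathcal V^N$ that recovers $(U^N,V^N)$ with probability at least $1-\epsilon$.

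**Definition 2 (Transmissibility and maximal rate).** The source is *transmissible* if, for every $\epsilon>0$, an $(n,n,\epsilon)$ code exists for some $n\ge1$. The *maximal rate* $r^*$ is the supremum of all $r$ such that, for every $\epsilon>0$, there is an $(N,n,\epsilon)$ code with $N\ge rn$.

### B. Background

**Theorem 1 (Cover, El Gamal, and Salehi [5]).** *The source is transmissible if, for some distribution $P_{X_0}P_{UV}P_{X_1|UX_0}P_{X_2|VX_0}P_{Y|X_1X_2}$,*
$$H(U|V)<I(X_1;Y|X_2,V,X_0),\tag{2}$$
$$H(V|U)<I(X_2;Y|X_1,U,X_0),\tag{3}$$
$$H(U,V|W)<I(X_1,X_2;Y|W,X_0),\tag{4}$$
$$H(U,V)<I(X_1,X_2;Y).\tag{5}$$

The next result is the known, computable side of the dichotomy.

**Theorem 2 (See [4], [5]).** *If $H(U,V)>0$ and $I(U;V|W)=0$, then*
$$r^*=\max\,\min\left\{\frac{I(X_1;Y|X_2,X_0)}{H(U|W)},\frac{I(X_2;Y|X_1,X_0)}{H(V|W)},\frac{I(X_1,X_2;Y|X_0)}{H(U,V|W)},\frac{I(X_1,X_2;Y)}{H(U,V)}\right\}.$$
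*The maximum is over $P_{X_0}P_{X_1|X_0}P_{X_2|X_0}$ with $|\mathcal X_0|\le|\mathcal X_1||\mathcal X_2|+2$, and ratios with zero denominator are omitted.*

For achievability, one compresses $W$, then compresses $U$ and $V$ given $W$, and uses the channel code with a common message from [4]. The converse is Fano's inequality, with $X_0$ equal to $W^N$ together with a random time index.

Körner [18] asks what a single-letter characterization should mean. Li [19] studies a logical notion that does not require the formula to be computable. Undecidability is known for network coding [20] and for some entanglement-assisted capacity problems [15], [21]. The problem here is classical and has two encoders, one decoder, and no memory. In the other direction, one can decide, up to a gap, which distributions of a *single* input pair the two encoders can produce from a given source [22]. The difficulty found below comes from dependence across channel uses.

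### C. Main Result

**Theorem 3 (Undecidability for every remaining source).** *Let $P_{UV}$ have computable entries and satisfy $I(U;V|W)>0$. There is an algorithm that maps a Turing machine $\mathsf M$ to a MAC and a rational $\delta>0$ with the following properties.*

1. *If $\mathsf M$ halts, then the source is transmissible.*
2. *If $\mathsf M$ does not halt, then every code with $N\ge(1-\delta)n$, at any blocklength, has error probability greater than $\delta$.*

The proof appears in Section V.

**Corollary 4.** *Fix a source as in Theorem 3 and a constant $c>0$.*

1. *No algorithm decides whether the source is transmissible over a given MAC, and no algorithm approximates $r^*$ to within $c$.*
2. *Every upper bound on $r^*$ that is the limit of a computable decreasing sequence is loose by more than $c$ for some MAC. So is every computable lower bound.*
3. *Suppose that $P_{UV}$ is rational. Among MACs over which the source is transmissible, the least $n$ for which an $(n,n,\epsilon)$ code exists is not bounded by a computable function of the MAC and $\epsilon$.*

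*Proof.* Undecidability of transmissibility is immediate. Using $k$ copies of a MAC in parallel multiplies $r^*$ by $k$. Take $k>3c/\delta$. Then $r^*\ge k$ if $\mathsf M$ halts, and $r^*<k-3c$ otherwise.

An upper bound that is always within $2c$ of $r^*$ is therefore less than $k$ exactly when $\mathsf M$ does not halt. If it could be computed from above, we could enumerate the machines that do not halt, which is impossible. Adding $c$ to a computable lower bound or estimate that is always within $c$ of $r^*$ would produce such an upper bound. This proves parts 1 and 2.

For part 3, a computable bound at $\epsilon=\delta$ would let us decide halting by searching through all codes up to that length. ∎

*Remark 1.* Theorems 2 and 3 cover every nonconstant source with computable probabilities. The dependence in Theorem 3 may be arbitrarily weak. The theorem applies to the doubly symmetric binary source with any rational crossover probability other than $0$, $1/2$, and $1$. It also applies to the binary source with probabilities $(1/2,1/6,1/6,1/6)$ that serves as the numerical example in [3].

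*Remark 2.* A maximum of continuous information expressions over auxiliary variables of computably bounded cardinality is computable. By Corollary 4, no such formula equals $r^*$ for all MACs, even if it uses blocks whose length is computed from the channel.

## IV. Moment Systems

In this section, all expectations are conditioned on a fixed value $w^N$ of $W^N$.

### A. Definitions

**Definition 3 (Moment system).** A moment system consists of finite label sets $\mathcal A$ and $\mathcal B$ and two finite lists $\mathcal F$ and $\mathcal G$ of real functions on $\mathcal A\times\mathcal B$, called *features*. For each $f\in\mathcal F$, the list $\mathcal G$ contains $f$ and $f^2-1$.

**Definition 4 (Strategy and defect).** A strategy of length $n$ consists of labels $A^n\in\mathcal A^n$ that are functions of $U^N$ and labels $B^n\in\mathcal B^n$ that are functions of $V^N$ and of randomness independent of the sources. For any feature $f$, write $f_i\triangleq f(A_i,B_i)$. The *defect* of the strategy is
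$$\sum_{i\in[n]}\sum_{g\in\mathcal G}(\mathbb E g_i)^2+\min\sum_{i\in[n]}\sum_{f\in\mathcal F}\|f_i-e_{i,f}\|^2.\tag{6}$$
The minimum is over orthonormal families $(e_{i,f})$ of random variables on an extension of the probability space.

A strategy is *$\Lambda$-sparse* if there are independent random variables such that each feature at each time depends on at most $\Lambda$ of them, and each of them enters at most $\Lambda$ such features.

Let $\mathsf G$ be the Gram matrix of the $f_i$, $f\in\mathcal F$, $i\in[n]$. By the polar decomposition, the minimum in (6) equals
$$\|\mathsf G^{1/2}-\mathsf I\|_F^2\le\|\mathsf G-\mathsf I\|_1.\tag{7}$$

### B. Background

Consider a finitely generated free group. Let $\mathcal S$ be the set of its generators and their inverses, and let $\mathcal L$ be the set of reduced words of length at most $L\ge1$. The identity is written $1$. When the group acts on the right on a finite set, the *pattern* of a point $x$ is the vector $(1\{xh=x\})_{h\in\mathcal L}$.

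**Theorem 5 (Bowen, Chapman, Lubotzky, and Vidick [11], [12]).** *From a Turing machine $\mathsf M$ one can compute $\mathcal S$, $L$, a set $\mathcal Z\subseteq\{0,1\}^{\mathcal L}$, and a rational $\lambda>0$ with the following properties.*

1. *If $\mathsf M$ halts, there is an action on a nonempty finite set in which every point has its pattern in $\mathcal Z$.*
2. *If $\mathsf M$ does not halt, then in every finite action at least a fraction $\lambda$ of the points have patterns outside $\mathcal Z$.*

This is the main theorem of [12] composed with the reduction from tailored games to subgroup tests in [11], whose loss in soundness is explicit. We have merged the finitely many challenges of a test into one. If $\mathcal Z$ is empty, then $\mathsf M$ does not halt and any fixed negative instance serves. We assume that $\mathcal Z$ is nonempty.

### C. An Undecidable Moment System

**Theorem 6.** *Fix a source as in Theorem 3. From $\mathsf M$ one can compute a moment system with computable features and integers $R\ge\max_wd_w$ and $\Lambda$ such that the following hold for all $N$ and $w^N$.*

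1. *If $\mathsf M$ halts, there is an $n_0$, depending only on $\mathsf M$, such that for every multiple $n$ of $n_0$ with $nR\le d(w^N)$, some $\Lambda$-sparse strategy of length $n$ has defect zero.*
2. *If $\mathsf M$ does not halt, then every strategy of length $n\ge1$ with $n(R+1)\ge d(w^N)$ has defect greater than $n/R$.*

We first describe the system. A *link* is a pair $(s,h)\in\mathcal S\times\mathcal L$ with $sh\in\mathcal L$. Number the links $t=1,\ldots,T$. Each link has two *ports*, $(t,+)$ and $(t,-)$, with weights
$$p_{(t,+)}\triangleq\frac{t}{2T+2},\qquad p_{(t,-)}\triangleq1-p_{(t,+)}.$$
Two weights sum to 1 exactly when they belong to the two ports of one link. Let $Q$ be a large integer, chosen at the end of the proof, and set $R\triangleq TQ$.

The label of encoder 1 consists of a number $a_{\ell,q}$ for each port $\ell$ and each $q\in[Q]$, taken from the finitely many values of the functions $\phi_{w,k}$. The label of encoder 2 consists of

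- numbers $b_{\ell,q}$, taken from the values of the functions $\psi_{w,k}$;
- signs $\alpha_s\in\{\pm1\}$ for $s\in\mathcal S\cup\{1\}$ and $\beta_h\in\{\pm1\}$ for $h\in\mathcal L$;
- a pattern $z\in\mathcal Z$.

For the link $t=(s,h)$, define
$$c_{(t,+)}\triangleq\frac{\alpha_s+2\beta_{sh}}{\sqrt5},\qquad c_{(t,-)}\triangleq-\frac{\alpha_1+2\beta_h}{\sqrt5}.$$
The *gate* of port $\ell$ is
$$\gamma_\ell\triangleq\sqrt{p_\ell}+\sqrt{1-p_\ell}\;c_\ell.$$

The list $\mathcal F$ consists of $\alpha_1$, $\beta_1$, and all products $a_{\ell,q}\gamma_\ell$. Besides the features required by Definition 3, the list $\mathcal G$ contains
$$a_{\ell,q},\qquad a_{\ell,q}^2-1,\qquad b_{\ell,q}^2-1,\qquad a_{\ell,q}b_{\ell,q}-\rho,\tag{8}$$
$$c_\ell,\qquad c_\ell^2-1,\qquad a_{\ell,q}^2c_\ell,\tag{9}$$
$$\beta_h\beta_1-z_h,\tag{10}$$
for all $\ell$, $q$, and $h$.

A *slot* is a triple $\sigma=(i,\ell,q)$ with $i\in[n]$. We write $a_\sigma,b_\sigma,c_\sigma,\gamma_\sigma,p_\sigma$ for the corresponding quantities at time $i$. There are $2nR$ slots, and $\sum_\sigma p_\sigma=nR$.

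*Proof of Theorem 6: part 1.* Let $n_0$ be the size of the action in Theorem 5. Taking disjoint copies gives an action on $[n]$ with all patterns in $\mathcal Z$. Encoder 2 draws independent uniform signs $\mu_i,\nu_i$, $i\in[n]$. At time $i$ it uses $\alpha_s=\mu_{is}$, $\beta_h=\nu_{ih}$, and the pattern of $i$.

For each link $t=(s,h)$, pair the slot $(i,(t,+),q)$ with the slot $(is,(t,-),q)$. This gives $nR\le d(w^N)$ pairs. Assign a distinct index $(j,k)$ with $k\le d_{w_j}$ to each pair. In both slots of the pair, use $a=\phi_{w_j,k}(U_j)$ and $b=\psi_{w_j,k}(V_j)$.

The signs are independent of the sources, and each $c_\sigma$ has mean 0 and variance 1. Hence all features in $\mathcal G$ have mean zero. Slots in different pairs have orthogonal $a$'s. The two slots $\sigma,\tau$ of one pair have $c_\tau=-c_\sigma$ and $p_\tau=1-p_\sigma$, so $\langle\gamma_\sigma,\gamma_\tau\rangle=0$. The variables $\mu_i,\nu_i$ are orthonormal and are orthogonal to every $a_\sigma\gamma_\sigma$. The defect is therefore zero.

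Each source pair $(U_j,V_j)$ is used in at most $2\max_wd_w$ slots, and each sign is used at no more than $|\mathcal L|$ times. This gives a computable $\Lambda$ that does not depend on the action. ∎

*Proof of Theorem 6: part 2.* Suppose that $d(w^N)\le n(R+1)$ and that a strategy has defect at most $n/R\le n/Q$. We construct an action that contradicts Theorem 5.

In this proof, constants in $O(\cdot)$ are computable from the source, $\mathcal S$, and $L$. They do not depend on $Q$, $n$, $N$, or the strategy. The symbol $o(1)$ denotes a quantity that is $O(Q^{-c})$ for an absolute constant $c>0$, and $o(n)$ and $o(nQ)$ mean $o(1)\,n$ and $o(1)\,nQ$. For numbers indexed by slots, $y_\sigma\doteq y'_\sigma$ means $\sum_\sigma|y_\sigma-y'_\sigma|=o(nQ)$.

By the Cauchy-Schwarz inequality, the mean of each feature in (8) and (9) is $\doteq0$. Let $e_\sigma$ be the member of the optimal orthonormal family in (6) that corresponds to $a_\sigma\gamma_\sigma$. Then $\|a_\sigma\gamma_\sigma-e_\sigma\|^2\doteq0$.

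*Step 1: The labels $a_\sigma$ lie close to $\mathcal H$.* Expanding $\|\mathbb E[a_\sigma|V^N]-\rho b_\sigma\|^2\ge0$ and applying (1) gives
$$(\rho^2-\rho_2^2)\|a_\sigma^\perp\|^2\le(\mathbb Ea_\sigma)^2+\rho^2\mathbb E[a_\sigma^2+b_\sigma^2]-2\rho\,\mathbb E[a_\sigma b_\sigma].$$
The right side is $\doteq0$ by (8). If $\mathsf P$ denotes the orthogonal projection onto $\mathcal H$, it follows that $\|a_\sigma-\mathsf Pa_\sigma\|^2\doteq0$.

*Step 2: The labels must overlap.* Define $x_\sigma\triangleq\mathsf Pe_\sigma/\sqrt{p_\sigma}$. Since the $e_\sigma$ are orthonormal,
$$\sum_\sigma p_\sigma\langle x_\sigma,y\rangle^2\le\|y\|^2\quad\text{for all }y\in\mathcal H.\tag{11}$$
Summing over an orthonormal basis of $\mathcal H$ gives $\sum_\sigma p_\sigma\|x_\sigma\|^2\le n(R+1)$. By Step 1, (8), and (9),
$$\sqrt{p_\sigma}\,\langle x_\sigma,a_\sigma\rangle=\langle e_\sigma,\mathsf Pa_\sigma\rangle\doteq\mathbb E[a_\sigma^2\gamma_\sigma]\doteq\sqrt{p_\sigma}.$$
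Since $\|a_\sigma\|^2\doteq1$, we obtain
$$\sum_\sigma p_\sigma\|x_\sigma-a_\sigma\|^2\le n(R+1)-2nR+nR+o(nQ)=o(nQ).\tag{12}$$

Let $\Pi$ be the Gram matrix of the vectors $\mathsf Pe_\sigma$. Its eigenvalues lie in $[0,1]$, and its rank is at most $n(R+1)$. By (12), $\Pi_{\sigma\sigma}\doteq p_\sigma$. Therefore
$$\operatorname{tr}\Pi^2\ge\frac{(\operatorname{tr}\Pi)^2}{n(R+1)}\ge\operatorname{tr}\Pi-o(nQ).$$
Because $(\Pi^2)_{\sigma\sigma}\le\Pi_{\sigma\sigma}$ for every $\sigma$, this implies $(\Pi^2)_{\sigma\sigma}\doteq p_\sigma$.

Define the *overlaps* $m_{\sigma\tau}\triangleq\Pi_{\sigma\tau}^2$ for $\sigma\ne\tau$, and $m_{\sigma\sigma}\triangleq0$. They are symmetric, each row sum is at most 1, and
$$\sum_\tau m_{\sigma\tau}\doteq p_\sigma(1-p_\sigma).\tag{13}$$

*Step 3: Overlapping slots have orthogonal gates.* The gates may depend on the sources, so we first decouple them. Let $C$ be the collection of all signs $\alpha$ and $\beta$ at all times. Then $H(C)=O(n)$, with no factor of $Q$.

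Let $\boldsymbol\xi$ be the vector of basis variables $\phi_{w_j,k}(U_j)$. It depends on at most $n(R+1)$ independent source letters. Marton's inequality [23] states that a distribution at relative entropy $D$ from a product distribution on $k$ letters can be coupled to it with expected Hamming distance at most $\sqrt{kD/2}$. Apply it to the conditional distribution of these letters given each value of $C$, and average. This yields a copy $\tilde{\boldsymbol\xi}$ of $\boldsymbol\xi$ that is independent of $C$ and satisfies
$$\mathbb E|\boldsymbol\xi-\tilde{\boldsymbol\xi}|^2=O\big(\sqrt{n(R+1)H(C)}\big)=O(n\sqrt Q).$$

Write $x_\sigma=\mathbf x_\sigma^{\mathsf T}\boldsymbol\xi$, and set $\tilde x_\sigma\triangleq\mathbf x_\sigma^{\mathsf T}\tilde{\boldsymbol\xi}$. By (11), the matrix with rows $\mathbf x_\sigma^{\mathsf T}$ has operator norm $O(1)$. Hence $\|x_\sigma-\tilde x_\sigma\|^2\doteq0$. The gates are bounded, so (12) gives
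$$\|\gamma_\sigma\tilde x_\sigma-e_\sigma\|^2\doteq0.$$

Let $\mathsf A$ and $\mathsf E$ map a coefficient vector $(y_\sigma)$ to $\sum_\sigma y_\sigma\gamma_\sigma\tilde x_\sigma$ and $\sum_\sigma y_\sigma e_\sigma$, respectively. Conditioning on $C$ shows that $\|\mathsf A\|_{\rm op}=O(1)$. Since $\mathsf E$ is an isometry,
$$\|\mathsf A^*\mathsf A-\mathsf I\|_F^2\le(\|\mathsf A\|_{\rm op}+1)^2\,\|\mathsf A-\mathsf E\|_F^2=o(nQ).$$
By independence, the $(\sigma,\tau)$ entry of $\mathsf A^*\mathsf A$ is $\langle x_\sigma,x_\tau\rangle\langle\gamma_\sigma,\gamma_\tau\rangle$. Since $m_{\sigma\tau}\le\langle x_\sigma,x_\tau\rangle^2$, the Cauchy-Schwarz inequality gives
$$\sum_{\sigma,\tau}m_{\sigma\tau}\,|\langle\gamma_\sigma,\gamma_\tau\rangle|=o(nQ).\tag{14}$$

*Step 4: Overlapping slots belong to opposite ports of one link.* If $c_\sigma$ and $c_\tau$ have mean 0 and variance 1, then
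$$\langle\gamma_\sigma,\gamma_\tau\rangle=\Big(\sqrt{p_\sigma p_\tau}-\sqrt{(1-p_\sigma)(1-p_\tau)}\Big)+\tfrac12\sqrt{(1-p_\sigma)(1-p_\tau)}\;\|c_\sigma+c_\tau\|^2.\tag{15}$$
By (9) and the bound on the row sums, the errors in (15) contribute only $o(nQ)$ to (14).

The first term of (15) has the sign of $p_\sigma+p_\tau-1$, and there are finitely many weights. The second term is nonnegative. Thus (14) shows that the pairs with $p_\sigma+p_\tau>1$ have total overlap $o(nQ)$. On the other hand, by (13),
$$\sum_{\sigma,\tau}m_{\sigma\tau}(p_\sigma+p_\tau-1)=\sum_\sigma(2p_\sigma-1)p_\sigma(1-p_\sigma)+o(nQ)=o(nQ),$$
because the contributions of the two ports of each link cancel. So the pairs with $p_\sigma+p_\tau<1$ also have total overlap $o(nQ)$. Applying (14) and (15) to the remaining pairs gives
$$\sum_{p_\sigma+p_\tau\ne1}m_{\sigma\tau}=o(nQ),\qquad\sum_{p_\sigma+p_\tau=1}m_{\sigma\tau}\|c_\sigma+c_\tau\|^2=o(nQ).\tag{16}$$

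*Step 5: The overlaps define an action.* Write $f\approx f'$ if $\|f-f'\|=o(1)$, and let a first subscript denote time. By (6) and Markov's inequality, all but $o(n)$ times $i$ are *good*, in the following sense: $\alpha_{i,1}$ and $\beta_{i,1}$ are within $o(1)$ of their members of the orthonormal family, and the features (10) have mean $o(1)$ at time $i$. For distinct good times $i$ and $j$,
$$\langle\alpha_{i,1},\alpha_{j,1}\rangle=o(1),\qquad\langle\beta_{i,1},\beta_{j,1}\rangle=o(1).\tag{17}$$

Fix a link $t=(s,h)$. By (13), (16), and Markov's inequality, for all but $o(n)$ good times $j$ there is a time $i$ with $c_{i,(t,+)}\approx-c_{j,(t,-)}$. The four values of $\alpha+2\beta$ are at least 2 apart, so
$$\alpha_{i,s}\approx\alpha_{j,1},\qquad\beta_{i,sh}\approx\beta_{j,h}.\tag{18}$$
By (17), the first relation holds for at most one good $j$, given $i$ and $s$. Hence distinct times $j$ receive distinct times $i$, and these $i$ cover all but $o(n)$ times. For the same reason, the time $j$ attached to $i$ does not depend on $h$.

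Extend the matching $i\mapsto j$ for the link $(s,1)$ to a permutation $\pi_s$ of $[n]$. Then, for all but $o(n)$ times $i$ and all links $(s,h)$,
$$\beta_{i,sh}\approx\beta_{i\pi_s,h}.\tag{19}$$
Applying (19) to the links $(s,s^{-1})$ and $(s^{-1},1)$ gives $\beta_{i,1}\approx\beta_{i\pi_s\pi_{s^{-1}},1}$. By (17), $\pi_{s^{-1}}$ agrees with $\pi_s^{-1}$ outside $o(n)$ times.

Let the free group act on $[n]$ by letting each generator $s$ act as $\pi_s$. Induction on word length in (19) shows that $\beta_{i,h}\approx\beta_{ih,1}$ for all $h\in\mathcal L$ and all but $o(n)$ times $i$. Discard the $o(n)$ times $i$ for which some $ih$ is not good. At the remaining times, (10) and (17) give
$$\mathbb E[z_{i,h}]=\mathbb E[\beta_{i,h}\beta_{i,1}]+o(1)=1\{ih=i\}+o(1)\quad\text{for all }h\in\mathcal L.$$
So $z_i$ equals the pattern of $i$ with probability $1-o(1)$. Since $z_i$ always lies in $\mathcal Z$, the pattern of $i$ lies in $\mathcal Z$ at all but $o(n)$ times.

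All the bounds are effective. We can therefore compute a $Q\ge\max_wd_w$ for which the argument applies and fewer than $\lambda n$ times are exceptional. If $\mathsf M$ does not halt, this contradicts Theorem 5. ∎

## V. From Moment Systems to Channels

Fix the moment system of Theorem 6. In this section, constants in $O(\cdot)$ are computable from that system and the source, and $\theta>0$ is a small parameter.

### A. Two Channel Components

Give each encoder an extra *idle* label $\star$. Extend every feature by zero when either label is $\star$, and let $g^0$ be the indicator that exactly one label is $\star$. The *faint output* $Y^{\rm f}$ consists of $m\triangleq|\mathcal F|+|\mathcal G|+1$ signs that are independent given the labels $(A,B)$:

- for each $f\in\mathcal F$, a sign with mean $\theta^2f(A,B)$;
- for each $g\in\mathcal G\cup\{g^0\}$, a sign with mean $\theta^5g(A,B)$.

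Fix $w^N$ and a strategy of length $n$ that may use idle labels. Let $q_i$ be the probability that neither label at time $i$ is idle. Let $\Delta$ be the relative entropy of the $n$ faint outputs with respect to the uniform distribution. Both are computed given $W^N=w^N$.

**Lemma 7 (Faint outputs).** *The following hold for all $\theta$ below a computable positive threshold.*

1. *Suppose that the labels at a fixed set of times form a $\Lambda$-sparse strategy of defect zero, and that both labels are idle at all other times. Then $\Delta=O(\theta^{12})\,n$.*
2. *Suppose that $\Delta\le\theta^{11}n$. Then there is a strategy without idle labels, of some length $n'\ge\sum_iq_i-O(\sqrt\theta)\,n$, whose defect is $O(\sqrt\theta)\,n$.*

*Proof.* Appendix A. ∎

The second component carries the common part but almost nothing else. The next lemma is a quantitative form of the Gács-Körner theorem [17].

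**Lemma 8 (Agreement).** *Let $K_1$ and $K_2$ be functions of $U^N$ and $V^N$, respectively. Let $K=K_1$ if $K_1=K_2$, and let $K=\bot$ otherwise. Then $H(K|W^N)\le C_0$, where $C_0$ depends only on $P_{UV}$.*

*Proof.* Appendix B. ∎

### B. The Channel

Define
$$\eta\triangleq\theta^{11},\qquad c_0\triangleq H(U,V|W)-\frac{\eta\bar d}{R+\frac12},\qquad\delta_0\triangleq\eta\bar d\left(\frac1{R+\frac12}-\frac1{R+1}\right).$$
The channel inputs are $X_1=(A,E_1,K_1)$ and $X_2=(B,E_2,K_2)$. Here $A$ and $B$ are labels, possibly idle, $E_1,E_2\in\mathbb Z_{J_1}$, and $K_1,K_2\in[J_2]$. The output $Y=(Y^{\rm f},Y^{\rm a},Y^{\rm e})$ has three parts, which are independent given the inputs.

1. $Y^{\rm f}$ is the faint output.
2. $Y^{\rm a}=E_1+E_2+E_0$ in $\mathbb Z_{J_1}$. The distribution of the noise $E_0$ is a mixture of a point mass and the uniform distribution. It depends on the labels $(a,b)$ and has entropy $\log J_1-\kappa(a,b)$, where
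$$\kappa(a,b)\triangleq c_0+\eta\,1\{a\ne\star,\ b\ne\star\}-\big(m\log2-H(Y^{\rm f}|A=a,B=b)\big).\tag{20}$$
3. With probability $1/M$, $Y^{\rm e}$ equals the variable $K$ of Lemma 8. Otherwise it is an erasure.

Choose $J_1$ with $\log J_1>H(U,V|W)+1$. As $\theta\to0$, $\kappa$ tends uniformly to $H(U,V|W)$. Since $I(U;V|W)>0$, this limit exceeds both $H(U|V)$ and $H(V|U)$. Also, $\delta_0$ is a fixed positive multiple of $\theta^{11}$. We can therefore compute a rational $\theta$ such that Lemma 7 applies,
$$\max\{H(U|V),H(V|U)\}+\delta_0\le\kappa(a,b)<\log J_1\quad\text{for all }(a,b),\tag{21}$$
and the terms $O(\theta^{12})$ in (23) and $O(\eta\sqrt\theta)$ in (24) below are at most $\delta_0/4$. Then choose integers $M\ge4C_0/\delta_0$ and $J_2$ with $\log J_2\ge M(H(W)+1)$.

By (20), the entropy of $(Y^{\rm f},Y^{\rm a})$ given any input pair is
$$m\log2+\log J_1-c_0-\eta\,1\{a\ne\star,\ b\ne\star\}.$$
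Hence
$$I\big(X_1^n,X_2^n;(Y^{\rm f},Y^{\rm a})^n\,\big|\,W^N=w^N\big)\le nc_0+\eta\sum_{i=1}^nq_i-\Delta.\tag{22}$$
Equality holds when $E_1^n$ is uniform and independent of the sources and the other inputs.

This channel has computable entries. The algorithm of Theorem 3 outputs a rational channel whose rows are within total variation distance $\tau$ of it. Couple the two channels and apply Fano's inequality at each use. This shows that each mutual information below changes by at most $2H_b(\tau)+2\tau\log|\mathcal Y|$ per use, for all input distributions. Choose $\tau$ so that this is at most $\delta_0/4$. We analyze the unrounded channel and account for this error at the end of each argument.

### C. Proof of the Main Result

*Proof of Theorem 3: achievability.* Suppose that $\mathsf M$ halts. We apply Theorem 1 to blocks of $n$ source pairs and $n$ channel uses.

Both encoders know $w^n$. Let $n'$ be the largest multiple of $n_0$ with $n'R\le d(w^n)$. Since $R\ge\max_wd_w$, we have $n'\le n$. The encoders use the strategy from part 1 of Theorem 6 at the first $n'$ times and are idle afterwards. They draw $E_1^n$ and $E_2^n$ uniformly and independently. They set $K_1^n=K_2^n=X_0$, where $X_0$ is uniform on $[J_2]^n$. This input distribution has the form required by Theorem 1.

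We have $\mathbb E[n']\ge n\bar d/R-n_0$, and
$$\frac1R-\frac1{R+\frac12}\ge\frac1{R+\frac12}-\frac1{R+1}.$$
Equality in (22) and part 1 of Lemma 7 therefore give
$$\frac1nI(X_1^n,X_2^n;Y^n|W^n,X_0)\ge H(U,V|W)+\delta_0-O(\theta^{12})-\frac{\eta n_0}n.\tag{23}$$
For large $n$, condition (4) holds with a margin of at least $\delta_0/2$ per use.

The output $Y^{\rm e}$ carries $(\log J_2)/M\ge H(W)+1$ nats per use about $X_0$. Also,
$$I(X_1^n,X_2^n;Y^n|X_0)\ge I(X_1^n,X_2^n;Y^n|W^n,X_0).$$
So (5) holds with at least the same margin.

Given all other inputs and the sources, each of $E_1$ and $E_2$ conveys $\kappa(A,B)$ nats through $Y^{\rm a}$. By the chain rule and (21), conditions (2) and (3) hold with margin $\delta_0$ per use.

All four margins survive rounding, so the source is transmissible. ∎

*Proof of Theorem 3: converse.* Suppose that $\mathsf M$ does not halt, and consider an $(N,n,\epsilon)$ code with $N\ge(1-\delta)n$. If $N>n$, fix the last $N-n$ source pairs to their most favorable values. We may therefore assume that $N\le n$.

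We claim that, for every $w^N$,
$$\eta\sum_{i=1}^nq_i-\Delta\le\frac{\eta\,d(w^N)}{R+1}+O(\eta\sqrt\theta)\,n.\tag{24}$$
If $\Delta>\eta n$, the left side is negative. Otherwise, take the strategy of length $n'$ given by part 2 of Lemma 7. By part 2 of Theorem 6, either $n'\le d(w^N)/(R+1)$, or its defect exceeds $n'/R$. In the latter case $n'=O(\sqrt\theta)\,n$. Both cases give (24).

Now average over $W^N$, using $\mathbb E[d(W^N)]\le n\bar d$. By (22) and (24), the outputs $Y^{\rm f}$ and $Y^{\rm a}$ contribute at most $H(U,V|W)-3\delta_0/4$ per use. By Lemma 8, $Y^{\rm e}$ contributes at most $C_0/M\le\delta_0/4$ per use. These contributions can be added because the parts of the output are independent given the inputs. After rounding,
$$I(X_1^n,X_2^n;Y^n|W^N)\le n\Big(H(U,V|W)-\frac{\delta_0}4\Big).$$

Fano's inequality gives
$$N\,H(U,V|W)\le I(X_1^n,X_2^n;Y^n|W^N)+H_b(\epsilon)+\epsilon N\log|\mathcal U\times\mathcal V|.$$
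Combining the last two bounds with $(1-\delta)n\le N\le n$ yields
$$\frac{\delta_0}4\le\delta\,H(U,V|W)+H_b(\epsilon)+\epsilon\log|\mathcal U\times\mathcal V|.$$
We can compute a rational $\delta\in(0,1/2)$ for which this fails for all $\epsilon\le\delta$. ∎

## VI. Concluding Remarks

Over separate noiseless links, the dependence between two sources affects their limits only through a few entropies and moments [1]–[3]. Over a shared channel, that dependence is also a limited resource for coordinating the inputs, and the best way to spend it cannot be computed. Theorems 2 and 3 locate the boundary exactly: the limit is computable for all channels if and only if the sources are independent given their common part.

The input and output alphabets of our channels grow with the Turing machine. The result therefore leaves open the limits of particular small channels and of structured classes of channels. It suggests that further single-letter and finite-blocklength results for this problem must restrict the channel, since restricting the source alone cannot go beyond the case in [4].

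## Appendix A: Proof of Lemma 7

Index the faint signs at all times by $u$. Write the conditional mean of the sign $Y_u$ as $\theta_uf_u$, where $\theta_u\in\{\theta^2,\theta^5\}$ and $f_u$ is the corresponding feature.

*Part 1.* Signs at idle times, and signs for $g^0$, are uniform and independent of everything else. We ignore them. A sign with mean $y$ has relative entropy at most $y^2$ from the uniform distribution. By the chain rule and convexity,
$$\Delta\le\sum_u\theta_u^2\;\mathbb E\big[(\mathbb E[f_u|\mathcal O_u])^2\big],$$
where $\mathcal O_u$ consists of all other signs together with any chosen subset of the underlying independent variables.

Call two features *adjacent* if they depend on a common underlying variable. Let $\mathcal N_u$ be the set of variables used by $f_u$ and by the features adjacent to it. Let $\mathcal O_u$ include all variables outside $\mathcal N_u$, and write $\mathbb E'$ for the expectation over the variables in $\mathcal N_u$ under their prior. By Bayes' rule,
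$$\mathbb E[f_u|\mathcal O_u]=\frac{\mathbb E'\big[f_u\prod_v(1+\theta_vY_vf_v)\big]}{\mathbb E'\big[\prod_v(1+\theta_vY_vf_v)\big]}.$$
The products run over the $O(1)$ indices $v\ne u$ whose features depend on $\mathcal N_u$. The denominator is $1+O(\theta^2)$. Since $\mathbb Ef_u=0$, the numerator is
$$\sum_v\theta_vY_v\,\mathbb E'[f_uf_v]+O(\theta^4).$$

If $f_v$ is not adjacent to $f_u$, then $\mathbb E'[f_uf_v]=0$ by independence. If it is adjacent, then $\mathbb E'[f_uf_v]=\mathbb E[f_uf_v]$. This vanishes when $\theta_u=\theta_v=\theta^2$, because the defect is zero.

Hence $\mathbb E[f_u|\mathcal O_u]$ is $O(\theta^4)$ when $\theta_u=\theta^2$, and it is $O(\theta^2)$ when $\theta_u=\theta^5$. Each term in the bound on $\Delta$ is therefore $O(\theta^{12})$.

*Part 2.* Relative entropy with respect to a product distribution is superadditive. With Pinsker's inequality, this gives
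$$\sum_{i=1}^n\sum_{g\in\mathcal G\cup\{g^0\}}(\mathbb Eg_i)^2\le2\theta^{-10}\Delta\le2\theta n.\tag{25}$$
In particular, the absolute values of these means sum to $O(\sqrt\theta)\,n$.

Let $F_1$ and $F_2$ indicate that the respective labels at time $i$ are not idle. By (1), their correlation coefficient is at most $\rho$ whenever it is defined. Thus
$$\mathbb Eg^0_i=\mathbb E[(F_1-F_2)^2]\ge(1-\rho)\mathrm{Var}[F_1].$$
Also, $|q_i-\mathbb EF_1|\le\mathbb Eg^0_i$. It follows that
$$\sum_i\min\{q_i,1-q_i\}=O(\sqrt\theta)\,n.\tag{26}$$
Let $\mathcal I\triangleq\{i:q_i>1/2\}$ and $n'\triangleq|\mathcal I|$. By (26), $n'\ge\sum_iq_i-O(\sqrt\theta)\,n$.

Let $\mathsf G$ be the Gram matrix of the extended features $f_i$, $f\in\mathcal F$, $i\in\mathcal I$. Since $f^2-1\in\mathcal G$, (25) and (26) show that $\sum_u|\mathsf G_{uu}-1|=O(\sqrt\theta)\,n$.

Let $\mathsf G'$ be the off-diagonal part of $\mathsf G$. Let $\mathsf J$ be the matrix sign of $\mathsf G'$ with its diagonal set to zero. Then $\|\mathsf J\|_{\rm op}\le2$, and the vector $\mathbf Y$ of the corresponding output signs satisfies
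$$\mathbb E[\mathbf Y^{\mathsf T}\mathsf J\mathbf Y]=\theta^4\operatorname{tr}(\mathsf J\mathsf G')=\theta^4\|\mathsf G'\|_1.$$

Let $\mathbf Z$ be a standard Gaussian vector, and let $\tilde{\mathbf Y}$ be its vector of signs. Since $\mathsf J$ has zero diagonal,
$$\mathbb E[\mathbf Z^{\mathsf T}\mathsf J\mathbf Z\,|\,\tilde{\mathbf Y}]=\tfrac2\pi\,\tilde{\mathbf Y}^{\mathsf T}\mathsf J\tilde{\mathbf Y}.$$
For small $\theta$, Jensen's inequality and $\operatorname{tr}\mathsf J=0$ give
$$\log\mathbb E\exp\big(\theta^5\tilde{\mathbf Y}^{\mathsf T}\mathsf J\tilde{\mathbf Y}\big)\le-\tfrac12\log\det(\mathsf I-\pi\theta^5\mathsf J)\le20\,\theta^{10}|\mathcal F|\,n.$$
The Donsker-Varadhan inequality now yields
$$\theta^9\|\mathsf G'\|_1\le\Delta+20\,\theta^{10}|\mathcal F|\,n,$$
so $\|\mathsf G'\|_1=O(\theta)\,n$. Thus $\|\mathsf G-\mathsf I\|_1=O(\sqrt\theta)\,n$.

By (7) and (25), the expression (6), evaluated on the extended features at the times in $\mathcal I$, is $O(\sqrt\theta)\,n$. Finally, let each encoder replace $\star$ by a fixed label at those times. This changes the features at time $i$ only on an event of probability $1-q_i$. By (26), the resulting strategy of length $n'$ has defect $O(\sqrt\theta)\,n$. ∎

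## Appendix B: Proof of Lemma 8

Each conditional distribution $P_{UV|W=w}$ is indecomposable. By the hypercontractivity theorem of Ahlswede and Gács [24], there is an $s\in(1,2)$, depending only on $P_{UV}$, such that for all $w^N$ and all nonnegative $f$ and $g$,
$$\mathbb E[f(U^N)g(V^N)]\le\mathbb E[f^s]^{1/s}\,\mathbb E[g^2]^{1/2},$$
with expectations conditioned on $W^N=w^N$. Taking indicator functions gives
$$\mathbb P[K=k]\le\mathbb P[K_1=k]^{1/s}\,\mathbb P[K_2=k]^{1/2}\quad\text{for }k\ne\bot.$$

Let $\omega\triangleq(1/s+1/2)^{-1}<1$. The weighted inequality of arithmetic and geometric means gives $\sum_{k\ne\bot}\mathbb P[K=k]^\omega\le1$. Including $k=\bot$, the sum is at most 2. Shannon entropy is at most Rényi entropy of order $\omega<1$, so
$$H(K|W^N=w^N)\le\frac{\log2}{1-\omega}\triangleq C_0.$$
∎
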